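\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Sol}{\mathcal{S}}
\DeclareMathOperator{\capa}{cap}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\allowdisplaybreaks

\begin{document}

\title[Unbounded biharmonic functions on Lipschitz domains]{Unbounded biharmonic functions on Lipschitz domains and the Wiener test of higher order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study boundary continuity in the Dirichlet problem for elliptic equations of order $2m$ in $\R^n$. We show that for every $n\ge9$ there is a bounded Lipschitz domain, smooth except at one point, in which the clamped plate equation with a smooth compactly supported load has an unbounded solution. The same holds for $(-\Delta)^m$ when $m\ge3$ and $n\ge 2m+4$. Together with Maz'ya's positive results, this decides boundedness on Lipschitz domains in all dimensions but one for each $m$. We also prove that Wiener's condition is necessary for regularity for every homogeneous elliptic operator with constant real coefficients and every $n>2m$. This removes the weighted positivity hypothesis from one half of Maz'ya's Wiener test. Both results rest on a dyadic capacitary estimate that needs no maximum principle.
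\end{abstract}

\maketitle

\section{Introduction}

For equations of second order, continuity of solutions at a boundary point is decided by Wiener's test, and every boundary point of a Lipschitz domain passes it. For equations of higher order there is no maximum principle, and the test is available only under a positivity hypothesis. For the bilaplacian, that hypothesis fails from dimension eight onwards.

In this paper we answer two questions about the remaining dimensions. The first is whether polyharmonic Dirichlet solutions are continuous, or at least bounded, when the domain is Lipschitz. The second is whether Wiener's condition is still necessary for regularity. The answer is negative for the first question and positive for the second.

Let $n>2m$, and let
\[
L=(-1)^m\sum_{|\alpha|=|\alpha'|=m}a_{\alpha\alpha'}\partial^{\alpha+\alpha'}
\]
have constant real symmetric coefficients, with $\sum a_{\alpha\alpha'}\xi^{\alpha+\alpha'}>0$ for $\xi\neq0$. For a bounded open set $\Omega\subset\R^n$ and $f\in C_0^\infty(\Omega)$, we denote by $u_f$ the solution of
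\begin{equation}\label{dp}
Lu=f\quad\text{in }\Omega,\qquad u\in H_0^m(\Omega),
\end{equation}
extended by zero. We write $B(z,r)$ for open balls, $B_r=B(0,r)$, and $e_n=(0,\dots,0,1)$. A Lipschitz domain is one that is locally, after a rotation, the region above the graph of a Lipschitz function.

\begin{definition}
The point $0\in\partial\Omega$ is \emph{regular} for $L$ if $u_f(x)\to0$ as $\Omega\ni x\to0$ for every $f\in C_0^\infty(\Omega)$.
\end{definition}

For a compact set $K$ and a closed set $F$, put
\begin{gather*}
\capa(K)=\inf\bigl\{\|\nabla^m\theta\|_{L^2}^2:\ \theta\in C_0^\infty(\R^n),\ \theta=1\text{ near }K\bigr\},\\
\gamma(r)=\gamma_F(r)=r^{2m-n}\capa(F\cap\overline{B_r}).
\end{gather*}
With $F=\R^n\setminus\Omega$, Wiener's condition at the origin reads
\begin{equation}\label{W}
\sum_{j=0}^\infty\gamma(2^{-j})=\infty.\tag{W}
\end{equation}
The Bessel capacity gives the same condition; see \cite{AH96}. At a boundary point of a Lipschitz domain the terms of the series are bounded below, so \eqref{W} holds.

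Maz'ya \cite{Maz02,MazICM} proved that regularity is equivalent to \eqref{W} when $L$ is positive with its fundamental solution as a weight. For $(-\Delta)^m$ with $m\ge2$ and $n>2m$, this hypothesis holds exactly when
\begin{equation}\label{good}
m=2,\ n\le7,\qquad\text{or}\qquad m\ge3,\ n\le2m+2.
\end{equation}
He asked in \cite[Problems 1--4]{MazICM} whether the test, the pointwise Green function estimate and the boundedness of biharmonic solutions survive without it. Recently Li \cite{Li26} showed that, in high dimensions, \eqref{W} is not sufficient and the Green function has no bound $C(m,n)|x-x'|^{2m-n}$. His domain is obtained by removing from a ball a sequence of shrinking copies of a fixed set. Our main result is that boundedness already fails above a Lipschitz graph.

\begin{theorem}[Blow-up on Lipschitz domains]\label{theo_lip}
Let $L=(-\Delta)^m$, where
\begin{equation}\label{bad}
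m=2,\ n\ge9,\qquad\text{or}\qquad m\ge3,\ n\ge2m+4.
\end{equation}
There are a bounded Lipschitz domain $\Omega\subset\R^n$, with $0\in\partial\Omega$ and $\partial\Omega\setminus\{0\}$ of class $C^\infty$, a function $f\in C_0^\infty(\Omega)$, and numbers $0<\rho<1<\kappa$ such that
\[
(-1)^ku_f\ge\kappa^k\quad\text{on }B(\rho^ke_n,\rho^k/4)\subset\Omega,\qquad k=0,1,2,\dots
\]
In particular, $u_f$ is unbounded above and below, and the origin is irregular.
\end{theorem}

\begin{remark}\rm
Near the origin, $\Omega$ is invariant under the dilation $x\mapsto\rho x$. For $m=2$ it cannot be replaced by a domain with a conical point, where solutions are bounded in every dimension by a theorem of Maz'ya and Plamenevskii \cite{MP81}. The ranges \eqref{good} and \eqref{bad} leave out $n=8$ for $m=2$ and $n=2m+3$ for $m\ge3$. We do not decide the Lipschitz problem in those cases.
\end{remark}

Maz'ya's proof of the necessity of \eqref{W} also uses weighted positivity. Our second theorem dispenses with it, and so gives an affirmative answer to the necessity half of \cite[Problems 1 and 2]{MazICM}. The fundamental solution may even change sign.

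\begin{theorem}\label{theo_nec}
Let $L$ be as above, let $n>2m$, and let $\Omega$ be a bounded open set. If $0\in\partial\Omega$ is regular for $L$, then \eqref{W} holds.
\end{theorem}

Both theorems depend on one estimate. To state it, let $M(u;z,r)$ be the quadratic mean of $u$ over $B(z,r)$, and let $M(u,r)=M(u;0,r)$.

\begin{definition}
For a closed set $F$ and a ball $B$, the space $\Sol(F,B)$ consists of all $u\in L^2(B)\cap H^m_{\rm loc}(B)$ such that $Lu=0$ in $B\setminus F$ and $\eta u\in H_0^m(B\setminus F)$ for every $\eta\in C_0^\infty(B)$.
\end{definition}

\begin{theorem}\label{theo_pot}
There are $\omega_0,C>0$, depending only on $L$, with the following property. Let $0<r\le R$, $r_j=2^{-j}R$ and $u\in\Sol(F,B_R)$. Assume that
\[
\omega=\omega(r,R):=\sum_{j\ge0:\,r_j\ge r}\gamma(r_j)+\max_{j\ge0:\,r_j\ge r}\gamma(r_j)^{1/2}\le\omega_0 .
\]
Then there is $c\in\R$ such that, for all $s\in[r,R]$ and $b\in\R$,
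\begin{align}
M(u-b,s)&\le C\,M(u-b,R)+C\omega\,M(u,R),\label{pot1}\\
M(u-c,s)&\le C\,(s/R+\omega)\,M(u,R).\label{pot2}
\end{align}
\end{theorem}

The method comes from Hao's Wiener criterion at infinity on weighted graphs \cite{Hao26}, which in turn adapts the argument of Kilpel\"ainen and Mal\'y \cite{KM94}. There a solution is estimated by a dyadic sum of its charges, and charges are compared with capacities. Thus a set with a small Wiener sum, such as a thin thorn, is almost invisible. In our setting the charge $Lu$ is a distribution without a sign, and Lemma \ref{lem_charge} replaces the identity between charge and capacity. We use the resulting estimate to build an obstacle out of long vertical needles, which can lie under a Lipschitz graph. The needles imitate a half-cylinder that multiplies the solution by a factor less than $-1$, while their tails are invisible at the other scales.

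Repeating one obstacle at smaller and smaller scales is also the mechanism of \cite{Li26}, the work closest to ours. Imitating a boundary condition by many small obstacles is a classical device in homogenization \cite{MK06}. For certain anisotropic fourth order operators, an irregular conical point was found by Maz'ya and Nazarov \cite{MN86}. For the $L^p$ theory of the bilaplacian on Lipschitz domains, including the failure of gradient bounds when $n\ge4$, see \cite{DKV86,PV92,Shen06}.

\subsection*{Organization of the Paper}
Section \ref{pre} fixes notation and records a Caccioppoli inequality. Section \ref{lems} contains the capacitary lemmas. Theorems \ref{theo_pot} and \ref{theo_nec} are proved in Section \ref{theos}. Section \ref{cyl} analyses the half-cylinder, and Section \ref{lip} proves Theorem \ref{theo_lip}. Section \ref{example} gives two applications.

\section{Preliminaries}\label{pre}

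This section recalls the standard facts that we need. Unless stated otherwise, $C$ depends only on $L$ and on fixed cut-off functions. Sobolev norms are taken in their rotation invariant form. The energy form is
\[
\E(u,v)=\sum a_{\alpha\alpha'}\int\partial^\alpha u\,\partial^{\alpha'}v\,dx .
\]
Let $\mathcal D$ be the completion of $C_0^\infty(\R^n)$ in the norm $\|\nabla^mv\|_{L^2}$. By Plancherel's theorem, $\E$ is an equivalent inner product on $\mathcal D$. Since $n>2m$, Sobolev's inequality gives
\begin{equation}\label{sob}
\|v\|_{H^m(B_1)}\le C\|\nabla^mv\|_{L^2(\R^n)},\qquad v\in\mathcal D .
\end{equation}
The fundamental solution $\Gamma$ of $L$ is even, smooth away from $0$, and homogeneous of degree $2m-n$. In particular, $\nabla^j\Gamma\in L^1_{\rm loc}$ for $j\le m$. For $(-\Delta)^m$ it is a positive multiple of $|x|^{2m-n}$. If $Lh=0$ in $B_s$, then $h$ is smooth and
\begin{equation}\label{int}
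\|h\|_{C^m(B_r)}\le C(r,s)\|h\|_{L^1(B_s)},\qquad r<s .
\end{equation}
Note also that $\gamma(r)\le\capa(\overline{B_1})$ for every $F$ and $r$.

\begin{lemma}[Caccioppoli inequality]\label{lem_cac}
Let $0<r<s$, let $F$ be closed, and let $v,g\in H^m(B_s)$. Suppose that $Lv=0$ in $B_s\setminus F$ and that $\eta(v-g)\in H_0^m(B_s\setminus F)$ for all $\eta\in C_0^\infty(B_s)$. Then
\[
\|v\|_{H^m(B_r)}\le C(r,s)\bigl(\|v\|_{L^1(B_s)}+\|g\|_{H^m(B_s)}\bigr),
\]
with a constant independent of $F$.
\end{lemma}

\begin{proof}
Put $w=v-g$. For $r\le a<b\le s$, take a standard cut-off $\eta\in C_0^\infty(B_b)$ equal to $1$ on $B_a$. The equation gives $\E(w,\eta^2w)=-\E(g,\eta^2w)$. In $\E(\eta w,\eta w)-\E(w,\eta^2w)$, the terms containing two derivatives of $w$ of order $m$ cancel. Hence
\[
\|w\|_{H^m(B_a)}^2\le C(b-a)^{-2m}\|w\|_{H^m(B_b)}\bigl(\|w\|_{H^{m-1}(B_b)}+\|g\|_{H^m(B_s)}\bigr).
\]
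By the Gagliardo--Nirenberg inequality on $B_b$, we have $\|w\|_{H^{m-1}}\le C\|w\|_{H^m}^{\vartheta}\|w\|_{L^1}^{1-\vartheta}$ for some $\vartheta<1$. Young's inequality now gives, with $N=N(m,n)$,
\[
\|w\|_{H^m(B_a)}\le\tfrac12\|w\|_{H^m(B_b)}+C(b-a)^{-N}\bigl(\|w\|_{L^1(B_s)}+\|g\|_{H^m(B_s)}\bigr).
\]
Iterating along the radii $s-\tau^i(s-r)$, $i\ge0$, where $\tau^N=3/4$, proves the lemma.
\end{proof}

\section{Lemmas}\label{lems}

We now prove four auxiliary results. The first bounds the charge of a solution by the first power of the capacity.

\begin{lemma}\label{lem_charge}
Let $u\in\Sol(F,B_1)$ and $\sigma=Lu$. For every $\varphi\in C_0^\infty(B_{1/2})$,
\begin{align}
|\sigma(\varphi)|&\le C\gamma(1)^{1/2}M(u,1)\|\varphi\|_{H^m},\label{ch1}\\
|\sigma(\varphi)|&\le C\gamma(1)M(u,1)\|\varphi\|_{C^m}.\label{ch2}
\end{align}
\end{lemma}

\begin{proof}
Assume $M(u,1)=1$, and fix $\gamma\in(\gamma(1),\gamma(1)+1)$. By \eqref{sob}, there is $\theta\in C_0^\infty(\R^n)$ equal to $1$ near $F\cap\overline{B_1}$ with $\|\theta\|_{H^m(B_1)}\le C\gamma^{1/2}$. Lemma \ref{lem_cac} gives $\|u\|_{H^m(B_{9/10})}\le C$. Since $\sigma$ is supported in $F$,
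\begin{equation}\label{ch0}
|\sigma(\varphi)|=|\sigma(\theta\varphi)|=|\E(u,\theta\varphi)|\le C\gamma^{1/2}\|\varphi\|_{C^m},\qquad\varphi\in C_0^\infty(B_{9/10}).
\end{equation}

Take $\chi\in C_0^\infty(B_{9/10})$ equal to $1$ on $B_{4/5}$, and set $v=\Gamma*(\chi\sigma)$ and $h=u-v$. Then $Lh=0$ in $B_{4/5}$, so $v\in H^m_{\rm loc}(B_{4/5})$. For $\psi\in C_0^\infty(B_{4/5})$, estimate \eqref{ch0} yields
\[
\Bigl|\int v\psi\Bigr|=\bigl|\sigma\bigl(\chi\,(\Gamma*\psi)\bigr)\bigr|\le C\gamma^{1/2}\|\psi\|_{L^\infty}.
\]
Thus $\|v\|_{L^1(B_{4/5})}\le C\gamma^{1/2}$, and $\|h\|_{C^m(B_{3/4})}\le C$ by \eqref{int}.

With $g=-\theta h$ we have $v-g=u-(1-\theta)h$. Therefore Lemma \ref{lem_cac} applies in $B_{3/4}$ and gives
\[
\|v\|_{H^m(B_{1/2})}\le C\gamma^{1/2}.
\]
Since $\sigma=Lv$ in $B_{1/2}$, we obtain \eqref{ch1} with $\gamma$ in place of $\gamma(1)$. Applying this bound to $\theta\varphi$ gives $|\sigma(\varphi)|\le C\gamma\|\varphi\|_{C^m}$. Finally, let $\gamma\downarrow\gamma(1)$.
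\end{proof}

\begin{lemma}\label{lem_start}
Let $\Omega$ be bounded and open, $F=\R^n\setminus\Omega$, and $R,\varepsilon>0$. There is $f\in C_0^\infty(\Omega\setminus\overline{B_R})$ such that $u_f\in\Sol(F,B_R)$ and
\[
M(u_f-1,R)\le C\gamma(2R)^{1/2}+\varepsilon .
\]
\end{lemma}

\begin{proof}
By scaling, assume $R=1$. Let $K=F\cap\overline{B_2}$, and let $\theta$ be almost optimal for $\capa(K)$. Let $P$ be the $\E$-orthogonal projection of $\mathcal D$ onto the closure of $C_0^\infty(\R^n\setminus K)$, and put $U=\theta-P\theta$. By \eqref{sob}, we may assume that $M(U,1)\le C\gamma(2)^{1/2}+\varepsilon/2$. Take $\eta\in C_0^\infty(B_2)$ equal to $1$ near $\overline{B_1}$. Then
\[
w:=\eta(1-U)=\eta(1-\theta)+\eta P\theta\in H_0^m(\Omega).
\]
The linear space $Y=\{u_f:f\in C_0^\infty(\Omega\setminus\overline{B_1})\}$ is contained in $\Sol(F,B_1)$, so it suffices to show that $w$ lies in its closure in $H_0^m(\Omega)$. If $v\in H_0^m(\Omega)$ is $\E$-orthogonal to $Y$, then $v=0$ almost everywhere outside $\overline{B_1}$. Hence $\E(w,v)=-\E(U,v)$, and this vanishes because $\Omega\subset\R^n\setminus K$.
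\end{proof}

In the next two lemmas, and in Sections \ref{cyl}--\ref{example}, we write
\[
x=(y,t)\in\R^d\times\R,\qquad d=n-1,\qquad p=d-2m .
\]
We denote the unit sphere of $\R^d$ by $S$ and its normalized surface measure by $\varsigma$.

\begin{lemma}\label{lem_tube}
If $0<s\le r$ and $F\cap\overline{B_r}\subset\{|y|\le s\}$, then $\gamma(r)\le C(s/r)^p$.
\end{lemma}

\begin{proof}
Use the product of a cut-off in $y$ at scale $s$ and a cut-off in $t$ at scale $r$. Its derivatives of order $m$ are at most $Cs^{-m}$, and its support has measure at most $Crs^d$. So the capacity is at most $Crs^p$, while $n-2m=p+1$.
\end{proof}

Suppose now that $m\ge2$ and $p>0$. For small $\rho>0$, let
\begin{equation}\label{net}
\ell=\rho^{(p+1)/(d-1)},\qquad\{y_1,\dots,y_N\}\text{ a maximal $\ell$-separated subset of }S.
\end{equation}
Then $N\le C\rho^{-p-1}$. Since $p+1<d-1$, we also have $\rho/\ell\to0$ as $\rho\to0$.

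\begin{lemma}\label{lem_sieve}
If $v\in H^m(\{|y|<2\})$ vanishes on each ball $\{|y-y_i|<\rho\}$, then
\[
\int_Sv^2\,d\varsigma\le C\ell\,\|v\|_{H^m(\{|y|<2\})}^2 .
\]
\end{lemma}

\begin{proof}
Let $A_i=\{|y-y_i|<2\ell\}$ and $E_i=\|v\|_{H^m(A_i)}$. By the Sobolev--Poincar\'e inequality, there is a polynomial $\pi$ of degree less than $m$ with
\[
\|v-\pi\|_{L^{2d/p}(A_i)}\le CE_i,\qquad\|\nabla^j(v-\pi)\|_{L^2(A_i)}\le C\ell^{m-j}E_i\quad(j=0,1).
\]
Since $v=0$ for $|y-y_i|<\rho$, the equivalence of norms on polynomials gives
\[
|\pi(y_i)|\le C\rho^{-p/2}E_i,\qquad\|\pi-\pi(y_i)\|_{L^2(A_i)}\le C\ell\|\nabla\pi\|_{L^2(A_i)}\le C\ell E_i .
\]
Hence $\|v\|_{L^2(A_i)}^2\le C(\ell^d\rho^{-p}+\ell^2)E_i^2\le C\ell^2E_i^2$, because $\ell^{d-1}\rho^{-p}=\rho\le\ell$. The trace inequality at scale $\ell$ gives
\[
\int_{S\cap\{|y-y_i|\le\ell\}}v^2\,d\varsigma\le C\ell^{-1}\|v\|_{L^2(A_i)}^2+C\ell\|\nabla v\|_{L^2(A_i)}^2\le C\ell E_i^2 .
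\]
These caps cover $S$ and the balls $A_i$ have bounded overlap, so we may sum over $i$.
\end{proof}

\section{Theorems on Potential Estimates and Necessity}\label{theos}

We now sum the charge estimates over dyadic scales. Throughout this section $L$ is a general operator.

\begin{proof}[\textbf{Proof of Theorem \ref{theo_pot}}]
Assume $R=1$, and let $J$ be the largest index with $r_J\ge r$. It is enough to treat $s=r_j$ with $0\le j\le J$. Put $\sigma=Lu$ and $M^*=\max_{j\le J}M(u,r_j)$. Take $\chi\in C_0^\infty(B_{1/2})$ equal to $1$ on $B_{1/4}$, and define
\[
\chi_i=\chi(\cdot/r_i),\qquad v_i=\Gamma*(\chi_i\sigma).
\]
For $\psi\in C_0^\infty(B_1)$, Young's convolution inequality gives $\|\chi\,(\Gamma*\psi)\|_{H^m}\le C\|\psi\|_{L^2}$. By \eqref{ch1}, duality and scaling,
\[
M(v_i,r_i)\le C\gamma(r_i)^{1/2}M^*,\qquad i\le J .
\]
The function $\chi_i-\chi_{i+1}$ vanishes on $B_{r_i/8}$. For $|x|\le r_{i+4}$, we may therefore apply the rescaled estimate \eqref{ch2} to the test function $(\chi_i-\chi_{i+1})\Gamma(x-\cdot)$. This gives
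\[
|v_i(x)-v_{i+1}(x)|\le C\gamma(r_i)M^*,\qquad i\le J .
\]
Writing $v_0=\sum_{i<l}(v_i-v_{i+1})+v_l$ with $l=\max\{j-3,0\}$, we obtain
\begin{equation}\label{wolff}
M(v_0,r_j)\le C\omega M^*,\qquad0\le j\le J .
\end{equation}

The function $h=u-v_0$ satisfies $Lh=0$ in $B_{1/4}$. By \eqref{int} and \eqref{wolff} with $j=0$,
\begin{equation}\label{hb}
\sup_{B_{1/8}}\bigl(|h-b|+|\nabla h|\bigr)\le CM(u-b,1)+C\omega M^* .
\end{equation}
Consequently
\[
M(u-b,r_j)\le CM(u-b,1)+C\omega M^*,\qquad0\le j\le J,
\]
the cases $j\le2$ being trivial. Taking $b=0$ and $\omega_0$ small, we get $M^*\le CM(u,1)$, and \eqref{pot1} follows. Estimate \eqref{pot2} with $c=h(0)$ follows from \eqref{wolff} and \eqref{hb} with $b=0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{theo_nec}}]
Suppose that the series in \eqref{W} converges, and let $R=2^{-k}$. Both $\gamma(2R)$ and $\sup_{0<r\le R}\omega(r,R)$ tend to $0$ as $k\to\infty$. For large $k$, Lemma \ref{lem_start} and \eqref{pot1} with $b=1$ therefore give $f\in C_0^\infty(\Omega)$ such that
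\[
M(u_f-1,s)\le\tfrac12\qquad\text{for all }0<s\le R .
\]
Since $u_f=0$ outside $\Omega$, regularity of the origin would force $M(u_f-1,s)\to1$ as $s\to0$. Hence the origin is irregular.
\end{proof}

\section{Amplification by a Half-Cylinder}\label{cyl}

In this section and the next, $L=(-\Delta)^m$ and \eqref{bad} holds, so that $p\ge3$. We study functions that tend to $1$ at infinity and vanish on the lower part of the cylinder $Z=S\times\R$, with no condition on their normal derivatives there.

Fix $y_*\in S$. The potential of the sphere $S\times\{0\}$, evaluated on the axis and on $Z$, is
\[
q_0(t)=\Gamma(y_*,t),\qquad q_1(t)=\int_S\Gamma(y_*-y,t)\,d\varsigma(y).
\]
These kernels are even and positive, and they are $O(|t|^{-p-1})$ at infinity. They are bounded because $p+1<d-1$. Let $\beta=\int q_0\big/\int q_1$.

\begin{lemma}\label{lem_beta}
We have $\beta=2$ if $(m,n)=(2,9)$, and $\beta>2$ in all other cases of \eqref{bad}.
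\end{lemma}

\begin{proof}
Let $I_j=\int_S|y_*-y|^{2j-d}d\varsigma(y)$. Integration in $t$ gives $\beta=1/I_m$, and $I_1=1$ by Newton's theorem. Under $\varsigma$, the variable $|y_*-y|^2/4$ has the beta distribution with both parameters equal to $(d-1)/2$. So $I_j$ is a fixed multiple of $4^j\,\mathrm B(j-\frac12,\frac{d-1}2)$, and $I_{j+1}/I_j=4(2j-1)/(d+2j-2)$. Therefore
\[
\beta=\prod_{j=1}^{m-1}\frac{d+2j-2}{4(2j-1)}=\prod_{j=0}^{m-2}\frac{d+2j}{2m+2j}.
\]
For $m=2$ this is $d/4$. For $m\ge3$ and $d\ge2m+3$ it is at least $\prod_{i=m}^{2m-2}(1+\frac3{2i})$. The last product equals $33/16$ for $m=3$, and it increases with $m$ because $(1+\frac3{4m})^2>1+\frac3{2m}$.
\end{proof}

\begin{lemma}\label{lem_nu}
There is an even real function $\nu$ on $\R$ such that
\[
q_0=\nu*q_1,\qquad\int\nu=\beta,\qquad|\nu(t)|\le\frac{C}{1+t^2}.
\]
If $(m,n)=(2,9)$, then $t^5\nu(t)$ has a finite negative limit as $t\to+\infty$.
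\end{lemma}

\begin{proof}
The Fourier transform of $q_1$ satisfies
\[
\widehat q_1(\tau)=(2\pi)^{-d}\int_{\R^d}\frac{|\widehat\varsigma(\xi)|^2}{(|\xi|^2+\tau^2)^m}\,d\xi\ge C^{-1}(1+\tau^2)^{-m}.
\]
Since $p\ge3$, both $\widehat q_0$ and $\widehat q_1$ have two bounded continuous derivatives. For $j\le2$, all derivatives of $t^jq_0$ are integrable, so $\widehat q_0^{\,(j)}$ decays faster than any power. Thus $\widehat\nu:=\widehat q_0/\widehat q_1$ belongs to $W^{2,1}(\R)$, which gives the first three assertions.

Now let $(m,n)=(2,9)$. Then $q_0$ is a positive multiple of $(1+t^2)^{-5/2}$, so $\widehat q_0$ is a positive multiple of $\tau^2K_2(|\tau|)$, where $K_2$ is the modified Bessel function. It decays exponentially with all its derivatives, and it has the form $A_1(\tau)+A_2(\tau)\tau^4\log|\tau|$ with $A_1,A_2$ entire. Hence $\widehat q_0\in C^3(\R)$, and near $0$
\[
\widehat q_0^{\,(4)}=O\bigl(\bigl|\log|\tau|\bigr|\bigr),\qquad\widehat q_0^{\,(5)}=O(1/|\tau|).
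\]
The difference $e=q_1-q_0$ is bounded and $O(|t|^{-7})$, so $\widehat e$ has five bounded continuous derivatives. Set
\[
\lambda=\frac{\widehat e(0)}{\widehat q_1(0)^2}=\frac{1-\beta}{\widehat q_1(0)}<0,\qquad H=\widehat\nu-\lambda\widehat q_0=\frac{\widehat q_0}{\widehat q_0+\widehat e}-\lambda\widehat q_0 .
\]
For $j=4,5$, the coefficient of $\widehat q_0^{\,(j)}$ in $H^{(j)}$ is $\widehat e/\widehat q_1^{\,2}-\lambda=O(|\tau|)$. It follows that $H^{(4)}$ is continuous at $0$ and that $H^{(5)}=O(|\log|\tau||)$ there. Thus $H\in W^{5,1}(\R)$, and the Riemann--Lebesgue lemma gives $\nu(t)=\lambda q_0(t)+o(|t|^{-5})$.
\end{proof}

\begin{proposition}\label{prop_cyl}
For every $C_0$ there is $T\ge1$ with the following property. Let $w\in H^m_{\rm loc}(\R^n)$ satisfy:
\begin{enumerate}
\item[(i)] $M(w-1;z,r)\le C_0r^{-p/2}$ and $\|w\|_{H^m(B(z,3))}\le C_0$ for all $z\in\R e_n$ and $r\ge1$;
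\item[(ii)] the trace of $w$ vanishes on $S\times(-\infty,T)$;
\item[(iii)] $\E(w,\varphi)=0$ whenever $\varphi\in C_0^\infty(\R^n)$ vanishes on $Z$ or is supported in $\{t>T\}$.
\end{enumerate}
Then $w$ is smooth outside $Z$, and $w(0)<-1$.
\end{proposition}

\begin{proof}
Smoothness follows from (iii). Below, constants may depend on $C_0$ but not on $T$. Averaging over the rotations of $\R^d$ preserves (i)--(iii) and $w(0)$, so we may assume that $w$ is radial in $y$. Its trace on $Z$ is then a function $g(t)$. By (i),
\begin{equation}\label{gloc}
\sup_{a\in\R}\|g\|_{L^2(a,a+1)}\le C .
\end{equation}

\textbf{Claim.}
\begin{equation}\label{rep}
w(0)=1-\beta+\int_T^\infty\nu(t)g(t)\,dt .
\end{equation}

Take a radial $\chi\in C_0^\infty(\{|y|<2\})$ equal to $1$ on $S$, and define a distribution on $\R$ by $\mu(\psi)=\E(w,\chi\otimes\psi)$. For a test function $\varphi$, let $\overline\varphi(t)=\int_S\varphi(y,t)\,d\varsigma(y)$. The rotational average of $\varphi$ agrees with $\chi\otimes\overline\varphi$ on $Z$. So (iii) gives $\E(w,\varphi)=\mu(\overline\varphi)$, that is, $Lw=\varsigma\otimes\mu$.

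Let $w_\varepsilon,\mu_\varepsilon,g_\varepsilon$ be mollifications in $t$ at scale $\varepsilon<1$. By (i), $\mu_\varepsilon$ is a bounded function. The potential $V=\Gamma*(\varsigma\otimes\mu_\varepsilon)$ converges absolutely and is continuous, and
\[
|V(y,t)|\le C_\varepsilon\int_S|y-y'|^{-p}\,d\varsigma(y')\le C_\varepsilon(1+|y|)^{-p}.
\]
The function $w_\varepsilon-1-V$ is polyharmonic in $\R^n$, and its quadratic mean over $B_r$ tends to $0$ as $r\to\infty$. By the rescaled estimate \eqref{int}, it vanishes identically. Restricting to $Z$ and to the axis, we find
\[
g_\varepsilon-1=q_1*\mu_\varepsilon,\qquad w_\varepsilon(0,\cdot)-1=q_0*\mu_\varepsilon=\nu*(g_\varepsilon-1).
\]
Evaluate at $t=0$ and let $\varepsilon\to0$, using \eqref{gloc} and the decay of $\nu$. Since $g=0$ on $(-\infty,T)$, this proves the claim.

If $\beta>2$, the integral in \eqref{rep} is $O(1/T)$ by \eqref{gloc}. Hence $w(0)<-1$ for large $T$.

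It remains to treat $(m,n)=(2,9)$, where $\beta=2$ and $p=4$. For $t\ge T+2$, the function $w$ is biharmonic in $B(te_n,t-T)$. So (i) and \eqref{int} give $|g(t)-1|\le C(t-T)^{-2}$. Together with \eqref{gloc}, this shows that $\int_T^\infty|g-1|\le C$. If $-\lambda_0<0$ denotes the limit in Lemma \ref{lem_nu}, then
\[
w(0)+1=\int_T^\infty\nu+\int_T^\infty\nu\,(g-1)=-\frac{\lambda_0+o(1)}{4T^4}+O(T^{-5})
\]
as $T\to\infty$, uniformly in $w$. The right-hand side is negative for large $T$.
\end{proof}

\begin{remark}\rm
For the bilaplacian in $\R^9$, the full cylinder would give exactly $w(0)=-1$. The amplification in this dimension comes entirely from cutting off its upper part.
\end{remark}

\section{Counterexample for Lipschitz Domains}\label{lip}

We now imitate the half-cylinder by needles and repeat it at all scales. Let $T\ge1$, and let $\rho>0$ be small depending on $T$. Take the points $y_i$ from \eqref{net}, and put
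\[
R=\rho^{-1/2},\qquad\delta=\rho^{1/4}.
\]
Fix $\chi\in C_0^\infty(\{|y|<2\})$ with $0\le\chi\le1$ and $\chi=1$ near $\{|y|\le1\}$. For $y\neq0$, define
\[
\zeta(y)=\sum_{k\in\mathbb Z}\sum_{i=1}^N\chi\Bigl(\frac{\rho^ky-y_i}{\rho}\Bigr),\qquad
\Phi(y)=|y|\Bigl(T\zeta(y)-\rho^{-2}\bigl(1-\zeta(y)\bigr)\Bigr),
\]
and let $\Phi(0)=0$. The terms of $\zeta$ have disjoint supports, so $0\le\zeta\le1$. The function $\Phi$ is smooth away from $0$ and satisfies $\Phi(\rho y)=\rho\Phi(y)$. Hence it is Lipschitz on $\R^d$. The closed set
\[
F=\{(y,t):t\le\Phi(y)\}
\]
satisfies $\rho F=F$. With $y_0=0$, we have
\begin{align}
F&\supset\bigcup_{i=1}^N\{|y-y_i|\le\rho,\ t\le(1-\rho)T\},\label{in}\\
F\cap\overline{B_{2R}}&\subset\bigcup_{i=0}^N\{|y-y_i|\le2\rho,\ t\le(1+2\rho)T\}.\label{out}
\end{align}
The first inclusion is immediate. For the second, let $(y,t)\in F\cap\overline{B_{2R}}$ with $y\ne0$. If $\zeta(y)=0$, then $|y|\le2R\rho^2\le2\rho$. The terms of $\zeta$ with $k<0$ are supported in $\{|y|\le2\rho\}$, those with $k=0$ in the balls $\{|y-y_i|\le2\rho\}$, and those with $k>0$ in $\{|y|>4R\}$. Finally, $t\le T|y|$.

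\begin{proposition}\label{prop_step}
There is $T=T(m,n)$ such that the following holds for all sufficiently small $\rho$. If $u\in\Sol(F,B_R)$ and $M(u-1,R)\le\delta$, then there is a number $c\le-1-\rho$ with $M(u-c,\rho R)\le\delta$.
\end{proposition}

\begin{proof}
The constants in Steps 1 and 2 are independent of $T$, $\rho$ and $u$.

\smallskip
\textbf{Step 1: large scales.}
Let $z\in\R e_n$ with $|z|\le R/2$. Then $M(u-1;z,R/2)\le C\delta$. By \eqref{out}, $F\cap\overline{B_{2R}}\subset\{|y|\le2\}$. So Lemma \ref{lem_tube} shows that, for balls centred at $z$, we have $\omega(r,R/2)\le Cr^{-p/2}$ when $2\le r\le R/2$. This is at most $\omega_0$ once $r$ exceeds a fixed number $r_*$. By \eqref{pot1},
\begin{equation}\label{large}
M(u-1;z,r)\le C(\delta+r^{-p/2}),\qquad1\le r\le R/2,
\end{equation}
where the range $1\le r\le r_*$ follows by enlarging $C$. Lemma \ref{lem_cac} then gives
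\begin{equation}\label{energy}
\|u\|_{H^m(B(z,r))}\le C(r),\qquad1\le r\le R/8 .
\end{equation}
Let $C_0$ be the larger of the constant in \eqref{large} and $C(3)$. We fix $T$ by applying Proposition \ref{prop_cyl} with this $C_0$.

\smallskip
\textbf{Step 2: small scales.}
By \eqref{out}, $F\cap\overline{B_{1/2}}\subset\{|y|\le2\rho\}$. Lemma \ref{lem_tube} gives $\omega(\rho^{1/2},1/2)\le C\rho^{p/4}\le C\rho^{1/2}$. By \eqref{large} and \eqref{pot2}, there is $c$ with $|c|\le C$ such that
\begin{equation}\label{small}
M(u-c,s)\le Cs,\qquad\rho^{1/2}\le s\le1/2 .
\end{equation}
Since $\rho R=\rho^{1/2}$, we get $M(u-c,\rho R)\le C\rho^{1/2}\le\delta$ for small $\rho$.

\smallskip
\textbf{Step 3: the value of $c$.}
Suppose that, along a sequence $\rho\to0$, there are such functions $u_\rho$ whose constants satisfy $c_\rho>-1-\rho$. By \eqref{energy}, we may pass to a subsequence such that $u_\rho\to w$ weakly in $H^m$ and strongly in $L^2$ on every ball, and $c_\rho\to c_*\ge-1$. We check that $w$ satisfies the hypotheses of Proposition \ref{prop_cyl}.

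Condition (i) follows from \eqref{large} and \eqref{energy}, since $\delta\to0$.

Let $I$ be a compact interval in $(-\infty,T)$. For small $\rho$, inclusion \eqref{in} allows us to apply Lemma \ref{lem_sieve} to $u_\rho(\cdot,t)$ for almost every $t\in I$. Integrating in $t$ gives $\|u_\rho\|_{L^2(S\times I)}^2\le C(I)\ell\to0$. The trace operator is weakly continuous, so (ii) holds.

Let $\varphi\in C_0^\infty(\R^n)$. If $\varphi$ is supported in $\{t>T\}$, then $\varphi\in C_0^\infty(B_R\setminus F)$ for small $\rho$ by \eqref{out}, and so $\E(w,\varphi)=0$. Suppose instead that $\varphi=0$ on $Z$, and put
\[
\varphi_i(y,t)=\chi\Bigl(\frac{y-y_i}{2\rho}\Bigr)\varphi(y,t),\qquad0\le i\le N .
\]
These functions have disjoint supports, each of measure at most $C_\varphi\rho^d$. We have $|\nabla^m\varphi_0|\le C_\varphi\rho^{-m}$. For $i\ge1$, we have $|\varphi|\le C_\varphi\rho$ on the support of $\varphi_i$, and hence $|\nabla^m\varphi_i|\le C_\varphi\rho^{1-m}$. Therefore
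\[
\Bigl\|\nabla^m\sum_{i=0}^N\varphi_i\Bigr\|_{L^2}^2\le C_\varphi(\rho^p+N\rho^{p+2})\le C_\varphi\rho .
\]
By \eqref{out}, $\varphi-\sum_i\varphi_i\in C_0^\infty(B_R\setminus F)$ for small $\rho$. Thus $\E(u_\rho,\varphi)=\E(u_\rho,\sum_i\varphi_i)\to0$, which proves (iii).

Proposition \ref{prop_cyl} now gives $w(0)<-1$. On the other hand, \eqref{small} gives $M(w-c_*,s)\le Cs$ for all $s\le1/2$, so $w(0)=c_*\ge-1$. This is a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{theo_lip}}]
Fix $T$ and a small $\rho$ as in Proposition \ref{prop_step}. Let $\Omega$ be the domain
\[
\{(y,t):|y|<3R,\ \Phi(y)<t<3R\},
\]
with its two edges on $\{|y|=3R\}$ rounded off. It is a bounded Lipschitz domain, its boundary is smooth away from $0$, and its complement agrees with $F$ in $\overline{B_{2R}}$.

By Lemma \ref{lem_tube}, $\gamma(2R)^{1/2}\le C\rho^{p/4}$, which is $o(\delta)$ as $\rho\to0$. So, if $\rho$ is small enough, Lemma \ref{lem_start} gives $f\in C_0^\infty(\Omega)$ such that $u_0=u_f$ belongs to $\Sol(F,B_R)$ and $M(u_0-1,R)\le\delta$.

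Suppose that $u_k\in\Sol(F,B_R)$ and $M(u_k-1,R)\le\delta$. Take $c_k\le-1-\rho$ from Proposition \ref{prop_step}, and set $u_{k+1}(x)=u_k(\rho x)/c_k$. Since $\rho F=F$, we have $u_{k+1}\in\Sol(F,B_R)$, and
\[
M(u_{k+1}-1,R)=|c_k|^{-1}M(u_k-c_k,\rho R)\le\delta .
\]
By induction, $u_f(\rho^kx)=c_0\cdots c_{k-1}u_k(x)$ on $B_R$ for every $k$.

For small $\rho$, the ball $B(Re_n/2,R/4)$ does not meet $F$, by \eqref{out}. Hence \eqref{int} gives $u_k\ge1-C\delta\ge1/2$ on $B(Re_n/2,R/8)$. On this ball, therefore,
\[
(-1)^ku_f(\rho^kx)\ge\tfrac12(1+\rho)^k .
\]
Dilating $\Omega$ by the factor $2/R$ and doubling the solution, we obtain the theorem with $\kappa=1+\rho$.
\end{proof}

\section{Examples}\label{example}

We end with one application of each of Theorems \ref{theo_lip} and \ref{theo_nec}. The first shows that the estimate in \cite[Problem 3]{MazICM} fails on a single Lipschitz domain, even if its constant may depend on the domain.

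\begin{example}
Let $\Omega$ and $f$ be as in Theorem \ref{theo_lip}. Then $u_f\notin L^s(\Omega)$ for all large finite $s$. Moreover, there is no constant $C(\Omega)$ for which the Dirichlet Green function of $(-\Delta)^m$ satisfies
\[
|G(x,x')|\le C(\Omega)|x-x'|^{2m-n},\qquad x,x'\in\Omega .
\]
\end{example}

\begin{proof}
For every $k$ we have $\int_\Omega|u_f|^s\ge C^{-1}(\kappa^s\rho^n)^k$, which is unbounded in $k$ when $\kappa^s\rho^n>1$. The displayed estimate would make $u_f=\int_\Omega G(\cdot,x')f(x')\,dx'$ bounded.
\end{proof}

The second application is Lebesgue's spine, the counterpart at a finite point of the thorn in \cite{Hao26}.

\begin{example}
Let $n\ge2m+2$, and let $\psi$ be nondecreasing on $(0,1]$ with $0<\psi(t)\le t$. Suppose that $0\in\partial\Omega$ and that
\[
\overline{B_1}\setminus\Omega\subset\{0\}\cup\{(y,t):0<t\le1,\ |y|\le\psi(t)\}.
\]
If $\sum_j\bigl(2^j\psi(2^{-j})\bigr)^{n-1-2m}<\infty$, then the origin is irregular for every operator $L$ of order $2m$ considered in this paper.
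\end{example}

\begin{proof}
Lemma \ref{lem_tube} gives $\gamma(r)\le C(\psi(r)/r)^{n-1-2m}$. Hence \eqref{W} fails, and Theorem \ref{theo_nec} applies.
\end{proof}

\end{document}
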